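\documentclass[leqno,11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage{titlesec}
\usepackage{mathrsfs}
\usepackage{enumitem}
\setlist{nolistsep}
\titleformat{\section}{\normalfont\scshape}{\thesection .}{1em}{}

\title{The Eisenbud-Goto Bound for Projective Manifolds\\ up to an Absolute Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{ThA}{Main Theorem}
\theoremstyle{remark}
\newtheorem{num}[theorem]{}
\newtheorem{definition}[theorem]{Definition}

\newcommand\cE{\mathscr{E}}
\newcommand\cF{\mathscr{F}}
\newcommand\cI{\mathscr{I}}
\newcommand\cK{\mathscr{K}}
\newcommand\cL{\mathscr{L}}
\newcommand\cO{\mathscr{O}}
\newcommand\bP{\mathbf{P}}
\newcommand\bC{\mathbf{C}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
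\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\reg}{reg}

\begin{document}
\maketitle

{\small
We prove that a non-degenerate complex projective manifold of degree $d$ and codimension $e\ge1$ has
Castelnuovo-Mumford regularity at most $3(d-1)$, and at most $12(d-e)$. Thus the conjectured bound $d-e+1$
holds for all manifolds up to a factor that depends neither on the dimension nor on the codimension.
The proof combines Newton interpolation on the Galois closure of a finite projection with curvature
estimates for the conormal bundle.
}

\section*{Introduction}

Throughout, $X\subset\bP^r$ is a smooth irreducible complex projective variety which spans $\bP^r$. We write
$n\ge 1$ for its dimension, $e=r-n\ge 1$ for its codimension, $d$ for its degree and $g$ for its sectional genus.
A coherent sheaf $\cF$ is called $m$-regular when $H^i\cF(m-i)=0$ for all $i>0$, and $\reg(X)$ is the least $m$
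for which the ideal sheaf $\cI_X$ is $m$-regular. This number controls the degrees of the equations of $X$ and
of their syzygies.

The expected bound, going back to Gruson, Lazarsfeld and Peskine \cite{GLP} and to Eisenbud and Goto \cite{EG}, is
\begin{equation*}
\reg(X)\le d-e+1.
\end{equation*}
It is attained by suitable rational scrolls in every dimension, and it fails for singular varieties \cite{McCP}.
It is a theorem for curves \cite{GLP} and smooth surfaces \cite{Laz1}. General projections give it up to an
additive term for $n\le 14$ \cite{Kwak, CCG}.

In arbitrary dimension, the published bounds in terms of the degree lose a factor that grows with $n$ or $e$.
Mumford obtained $(n+1)(d-2)+2$ \cite{BM}. With $c=\min(n+1,e)$, Bertram, Ein and Lazarsfeld obtained $c(d-1)+1$
\cite{BEL}, which Noma improved to $c(d-c)+1$ \cite{Noma}. Kwak and J.~Park obtained $n(d-2)+1$ for $e\ge2$ \cite{KP}.
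Rathmann \cite{Rat} found bounds of another kind, linear in the coefficients of the Hilbert polynomial. They are
sharp for rational scrolls, but can be much larger than $d$: for the intersection of two hypersurfaces of equal
degree and fixed $n\ge 3$ they grow like $d^{(n+2)/2}$.

\medskip
We remove the dependence on the dimension and the codimension from the factor.

\begin{ThA}
Every non-degenerate smooth irreducible complex projective variety $X\subset\bP^r$ of degree $d$ and
codimension $e\ge 1$ satisfies
\begin{equation*}
\reg(X)\le 3(d-1)\qquad\text{and}\qquad \reg(X)\le 12(d-e).
\end{equation*}
\end{ThA}

There is no restriction on $n$, $r$ or $d$, and the second inequality is optimal up to the value of the constant.
The proof also gives the following.
\begin{enumerate}
\item[(i)] If $r\le 2n-2$, then $\reg(X)\le 2d-1$.
\item[(ii)] If $X$ is a scroll over a curve, then $\reg(X)\le d-e+1+5g$.
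\item[(iii)] If $n\ge 2$ and $X$ is not a scroll over a curve, then $\reg(X)\le 12(g+1)$.
\end{enumerate}
By (ii) and (iii), the two leading coefficients of the Hilbert polynomial suffice for a linear bound with absolute
constants. In the earlier versions of (ii), the coefficient of $g$ was $e-1$ (Niu and J.~Park \cite{NP}) and
$\min(e-1,n-2)$ for $n\ge2$ \cite{Rat}.

\bigskip
The problem is to show that $M=\oplus_l H^1\cI_X(l)$ vanishes in high degrees. Project $X$ finitely onto $\bP^n$
and pass to the Galois closure, so that the $d$ points of a general fiber are numbered $p_1,\dots,p_d$. Newton's
interpolation procedure writes a section $s$ of $\cO_X(l)$ as a polynomial: subtract the value at $p_1$, divide by
the linear forms vanishing at $p_1$, and repeat with $p_2$. Each of the $d-1$ divisions lowers the degree by one,
and a trace brings the result back to $\bP^r$. The obstruction to a division lies in the cohomology of the exterior
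powers of the conormal bundle $N^\vee$. We show that it vanishes in degrees $\ge 2d-2$ by constructing Nakano positive
metrics on twists of these bundles. The main tool is the numerical criterion of G.~Chen \cite{Chen} and Fang and Ma
\cite{FM} for solving equations of Monge-Amp\`ere type. When $d$ is smaller than about $n^2/2$, we also use
the Barth-Larsen theorem and the lines on $X$.

We do not prove the conjecture itself, and in low dimension the results quoted above remain better than ours.

Section 1 deduces the Main Theorem from a positivity statement for $N^\vee$. Section 2 proves that statement.
Section 3 describes what is missing for a sharper result.

\section{Proofs}

We first name the positivity condition that the interpolation argument needs.

\begin{definition}
$X$ has property $(P_k)$ if the bundle $(\wedge^aN^\vee)(k+n+1)$ admits a Nakano positive Hermitian metric for
every $a$ with $1\le a\le\min(n,e)$.
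\end{definition}

Clearly $(P_k)$ implies $(P_{k+1})$.

\begin{num}[Notation and standard facts]\label{facts}
Let $H$ be the hyperplane class, $S$ the homogeneous coordinate ring of $\bP^r$, $A$ that of $X$, and
$R=\oplus_l H^0\cO_X(l)$. Then $M=R/A$. If $l\ge0$, $M_l=0$ and $\cO_X$ is $l$-regular, then $\reg(X)\le l+1$.
We use the following facts.
\begin{enumerate}
\item[(a)] $\cO_X$ is $(d-1)$-regular. This follows from Kodaira vanishing, since Mumford's double point divisor
$(d-n-2)H-K_X$ is base point free \cite{BM, KP}.
\item[(b)] Castelnuovo's bound: $g\le\sum_{j\ge1}\max(d-1-je,0)$.
\item[(c)] (Grauert-Riemenschneider \cite{GR}.) Let $p\colon Y\to X$ be a generically finite surjection from a
projective manifold, and $E$ a Nakano positive bundle on $X$. Then $H^q(p_*\omega_Y\otimes E)=0$ for $q>0$.
\end{enumerate}
For (c), recall that $R^jp_*\omega_Y=0$ for $j>0$, so the group equals $H^q(\omega_Y\otimes p^*E)$. The bundle
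$p^*E$ is Nakano semipositive, and positive where $p$ is \'etale. By the Bochner-Kodaira-Nakano identity a harmonic
representative vanishes on that open set, hence everywhere by unique continuation.
\end{num}

\begin{lemma}\label{tensor}
Let $\cF$ be a torsion-free coherent sheaf on $X$ which is $m$-regular for some $m\ge0$, and put
$F=\oplus_{j\ge0}H^0\cF(j)$. Let $l>m$. Assume that $\cO_X$ is $(l-m-1)$-regular and that
\begin{equation*}
H^a\big(\wedge^aN^\vee\otimes\cF(l)\big)=0\qquad\text{for all $a\ge1$.}
\end{equation*}
Then $(M\otimes_SF)_l=0$.
\end{lemma}

\begin{proof}
The module $F$ is $m$-regular, because its local cohomology $H^0$ is zero and its local cohomology $H^1$ lives in
negative degrees. So it has a finite free resolution $F_\bullet$ over $S$ with $F_j$ generated in degrees $\le m+j$.
Consider the complex of sheaves $C^{-j}=\cI_X\otimes\widetilde{F_j}(l)$ and the spectral sequence
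\begin{equation*}
E_1^{-j,q}=H^q(C^{-j})\Longrightarrow \mathbf H^{q-j}(C^\bullet).
\end{equation*}
We have $E_2^{0,1}=(M\otimes_SF)_l$. No differential leaves this term, and those arriving come from subquotients of
$E_1^{-q,q}$, $q\ge2$. Now $E_1^{-q,q}$ is a sum of groups $H^q\cI_X(i)$ with $i\ge l-m-q$, and these vanish by the
assumption on $\cO_X$. Hence $(M\otimes_SF)_l$ injects into $\mathbf H^1(C^\bullet)$.

As $X$ is a local complete intersection and $\cF$ is an $\cO_X$-module, the cohomology sheaf of $C^\bullet$ in degree
$-j$ is $\Tor_j(\cI_X,\cF)(l)\cong\wedge^{j+1}N^\vee\otimes\cF(l)$. Its $H^{j+1}$ vanishes by assumption, so
$\mathbf H^1(C^\bullet)=0$.
\end{proof}

In the next proof, a base change turns $X$ into a union of $d$ sections of a vector bundle, each defined by linear
equations. The use of the product of their ideals was suggested by the case of subspace arrangements \cite{DS}.

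\begin{theorem}\label{newton}
If $X$ has property $(P_k)$ for some $k\ge d$, then $\reg(X)\le k+d-1$.
\end{theorem}

\begin{proof}
By (\ref{facts})(a) it suffices to show that $M_l=0$ for $l=k+d-2$.

\emph{The cover.} Choose coordinates $x_0,\dots,x_n,w_1,\dots,w_e$ such that $\pi=(x_0:\dots:x_n)$ is a finite
morphism $X\to\bP^n$ of degree $d$, and put $S'=\bC[x_0,\dots,x_n]$. Normalize $\bP^n$ in a Galois closure of
$\bC(X)/\bC(\bP^n)$, and let $Y$ be a projective resolution of the result. There are generically finite morphisms
$f\colon Y\to\bP^n$ and $p_1,\dots,p_d\colon Y\to X$ with $\pi p_i=f$ and
\begin{equation}\label{fiber}
\pi^{-1}(f(y))=\{p_1(y),\dots,p_d(y)\}\qquad\text{for general $y\in Y$.}
\end{equation}
Each $p_i^*\cO_X(1)$ equals $f^*\cO_{\bP^n}(1)$, which we call $\cO_Y(1)$. Consider the graded $S'$-module
\begin{equation*}
\Omega=\oplus_{j\ge0}H^0\omega_Y(n+1+j).
\end{equation*}
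Pullback by $p_i$ extends its $S'$-module structure to an $R$-module structure, and we write $\Omega_i$ for this module.
Since $\omega_Y(n+1)=\omega_Y\otimes f^*\omega_{\bP^n}^{-1}$, the trace $f_*\omega_Y\to\omega_{\bP^n}$ gives an
$S'$-linear map $\Tr\colon\Omega\to S'$ of degree $0$. If $\eta_0\in\Omega$ is the Jacobian of $f$, which has degree
$0$, then at a general point $z\in\bP^n$
\begin{equation*}
(\Tr\eta)(z)=\sum_{f(y)=z}(\eta/\eta_0)(y).
\end{equation*}
In particular $\Tr\eta_0=\deg f\ne0$.

\emph{Division.} On $\widehat M=M\otimes_{S'}\Omega$ and on $R\otimes_{S'}\Omega$ we have commuting operators of
degree one,
\begin{equation*}
\delta_{i,b}=w_b\otimes1-1\otimes p_i^*w_b\qquad(1\le i\le d,\ 1\le b\le e).
\end{equation*}
For fixed $i$, the quotient $\widehat M/\sum_b\delta_{i,b}\widehat M$ is $M\otimes_S\Omega_i$. By (\ref{facts})(c) the
sheaf $\cF=p_{i*}\omega_Y(n+1)$ is $0$-regular. By $(P_k)$ and (\ref{facts})(a),(c), Lemma \ref{tensor} applies to it
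in every degree $j\ge k$. Therefore
\begin{equation*}
\widehat M_j=\sum_b\delta_{i,b}\widehat M_{j-1}\qquad\text{for all $j\ge k$ and all $i$.}
\end{equation*}
We use this for $i=1,\dots,d-1$ in the degrees $l,l-1,\dots,k$. It follows that $\widehat M_l$ is spanned by the
classes of elements
\begin{equation*}
\Delta(s\otimes\eta),\qquad \Delta=\delta_{1,b_1}\cdots\delta_{d-1,b_{d-1}},
\end{equation*}
with $s\in R$ and $\eta\in\Omega$ homogeneous.

\emph{The trace.} Let $\tau=1\otimes\Tr\colon R\otimes_{S'}\Omega\to R$. At a general point $x\in X$, the element
$\tau\Delta(s\otimes\eta-1\otimes(p_d^*s)\eta)$ takes the value
\begin{equation*}
\sum_{f(y)=\pi(x)}\ \prod_{i=1}^{d-1}\big(w_{b_i}(x)-w_{b_i}(p_i(y))\big)\cdot\big(s(x)-s(p_d(y))\big)\cdot(\eta/\eta_0)(y).
\end{equation*}
Every summand is zero, because $x$ is one of the $p_i(y)$ by \eqref{fiber}. Hence
\begin{equation*}
\tau\Delta(s\otimes\eta)=\tau\Delta\big(1\otimes(p_d^*s)\eta\big).
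\end{equation*}
The right side is a polynomial in the $w_b$ with coefficients in $S'$, so it lies in $A$. Thus the map
$\widehat M_l\to M_l$ induced by $\tau$ is zero. It is also surjective, since $\tau(s\otimes\eta_0)=(\deg f)s$.
So $M_l=0$.
\end{proof}

The following theorem is proved in section 2.

\begin{theorem}\label{positive}
If $n\ge3$, then $X$ has property $(P_{2d-2})$. If $e\le n-2$, then $X$ has property $(P_d)$.
\end{theorem}

For scrolls, $d$ can be much larger than $d-e$, and we need a variant with fewer divisions. It uses an auxiliary line
bundle on the base curve, as in \cite{GLP} and \cite{NP}.

\begin{proposition}\label{scroll}
If $X$ is a scroll over a curve $B$ of genus $g$, then $\reg(X)\le d-e+1+5g$.
\end{proposition}

\begin{proof}
The cases $n=1$ \cite{GLP} and $g=0$ \cite{NP, Rat} are known, so let $n\ge2$ and $g\ge1$. Write
$\phi\colon X=\bP(\cE)\to B$, $V=H^0\cO_{\bP^r}(1)\subset H^0\cE$, and $\cK=\Ker(V\otimes\cO_B\to\cE)$. The bundle
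$\cK$ has rank $e+1$ and degree $-d$. Let $\mu^-$ denote the smallest Harder-Narasimhan slope. It is additive under
tensor products, and a bundle with $\mu^->2g-2$ has no $H^1$.

Two fibers of $\phi$ are disjoint linear spaces, so $\cE(-b)$ is generically generated by sections for $b\in B$, and
$\mu^-(\cE)\ge1$. For a subbundle $\cK'\subset\cK$, the bundle $\cE'=(V\otimes\cO_B)/\cK'$ is globally generated and
$V\subset H^0\cE'$. Hence $\dim V\le h^0\cE'\le\deg\cE'+\rk\cE'$, that is, $\deg\cK'\le-\rk\cK'$. So the $e+1$ slopes
of $\cK$ are $\le-1$. Their sum is $-d$, whence
\begin{equation*}
\mu^-(\wedge^j\cK)\ge-(d-e+1)\qquad\text{for $j\le2$.}
\end{equation*}
Choose a line bundle $\cL$ of degree $d-e+4g-2$ on $B$. Then $\mu^-(\wedge^j\cK\otimes\cL)\ge4g-3$ for $j\le2$, so
these bundles have no $H^1$.

We apply Lemma \ref{tensor} to $\cF=\phi^*\cL$. The sheaf $\cO_X(j)$ has no higher direct images for $j\ge1-n$.
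It follows that $\cF$ is $1$-regular and that $\cO_X$ is $2g$-regular. Comparing the Euler sequences of $\bP^r$ and
$\bP(\cE)$ gives
\begin{equation*}
0\to N^\vee\to\phi^*\cK(-1)\to\phi^*\omega_B\to0.
\end{equation*}
So $\wedge^aN^\vee\otimes\cF(l)$ has a left resolution whose $j$-th term is
\begin{equation*}
\phi^*\big(\wedge^{q+1}\cK\otimes\omega_B^{-j-1}\otimes\cL\big)(l-q-1),\qquad q=a+j,
\end{equation*}
and it suffices that this term has no $H^q$. Let $l\ge2$. For $2\le q\le n$ there are no higher direct images, so
$H^q=0$. For $q=1$ the direct image $\wedge^2\cK\otimes\omega_B^{-1}\otimes\cL\otimes S^{l-2}\cE$ has
$\mu^-\ge2g-1$. Thus $(M\otimes_SF)_l=0$ for $l\ge2g+2$, where $F=\oplus_{j\ge 0}H^0(\cL\otimes S^j\cE)$.

Put $U_0=H^0\cL$ and $U_1=H^0(\cK\otimes\cL)$. The Koszul resolution of $S^j\cE$ by the bundles
$\wedge^i\cK\otimes S^{j-i}V$ and the vanishing of $H^1(\wedge^i\cK\otimes\cL)$ for $i=1,2$ give a presentation
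\begin{equation*}
S(-1)\otimes U_1\to S\otimes U_0\to F\to0.
\end{equation*}
So $M_{l-1}\otimes U_1\to M_l\otimes U_0$ is surjective for $l\ge2g+2$. Let $\nu=\dim U_0=d-e+3g-1$. Applying this
map in one tensor factor after another, we see that
\begin{equation*}
M_{l-\nu}\otimes U_1^{\otimes\nu}\to M_l\otimes U_0^{\otimes\nu}\to M_l\otimes\wedge^\nu U_0
\end{equation*}
is surjective for $l=2g+1+\nu=d-e+5g$. The composite is given by the maximal minors of the presentation. They
vanish on $X$, so they annihilate $M$. Hence $M_l=0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem and of \textup{(i)--(iii)}]
For $n\le2$ we have $\reg(X)\le d-e+1\le 3(d-1)$ by \cite{GLP, Laz1}. For $n\ge3$, Theorems \ref{newton} and
\ref{positive} give $\reg(X)\le3(d-1)$, and also (i). Statement (ii) is Proposition \ref{scroll}.

For (iii) we recall why $d\le4g+5$ when $n\ge2$ and $X$ is not a scroll over a curve. By adjunction theory
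\cite[\S7.2]{BS}, either $X$ is a quadric or a Veronese surface, so that $d\le4$, or $K_X+(n-1)H$ is nef. In the second
case a general surface section $\Sigma$ satisfies
\begin{equation*}
0\le(K_\Sigma+H)^2=K_\Sigma^2+4g-4-d.
\end{equation*}
We may assume $d>2g-2$. Then $K_\Sigma\cdot H<0$, so $\Sigma$ has negative Kodaira dimension and $K_\Sigma^2\le9$.
Hence $d\le4g+5$, and $\reg(X)\le3(d-1)\le12(g+1)$.

It remains to prove $\reg(X)\le12(d-e)$, and we may assume $n\ge 2$. If $d\ge2e$, then $3(d-1)<6(d-e)$. If $d<2e$, then
$g\le d-e-1$ by (\ref{facts})(b), and the bound follows from (ii) or (iii).
\end{proof}

\section{Geometry of the conormal bundle}

In this section $n\ge3$. Subvarieties are irreducible, and may be equal to $X$.

\begin{num}[Chern forms]\label{chern}
Put $G=N(-1)$ and $c_j=c_j(G)$, so that $c_1=K_X+(n+1)H$. There is an exact sequence
\begin{equation*}
0\to\widehat T\to\bC^{r+1}\otimes\cO_X\to G\to0,
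\end{equation*}
where $\widehat T_x$ is the affine tangent space, of dimension $n+1$. We use the metrics induced by the standard metric
on $\bC^{r+1}$, and identify a Hermitian form $(h_{jk})$ on $T_xX$ with the form
$\frac{i}{2\pi}\sum h_{jk}dz_j\wedge d\bar z_k$.

For $v\in\widehat T_x$ let $\beta_v\colon T_xX\to G_x$ be the second fundamental form, obtained by differentiating a
local section of $\widehat T$ through $v$. Put $\chi_v(\xi)=|\beta_v\xi|^2$.

Let $\rho\colon\mathbf T\to X$ be the bundle of lines in $\widehat T$, and $\Xi$ the pullback of the Fubini-Study form
under $\mathbf T\to\bP^r$. The closed form $\gamma_j=\rho_*\Xi^{n+j}$ represents $c_j$, because
$c(G)=c(\widehat T)^{-1}$. In a frame of $\widehat T$ that is normal at $x$, the value of $\Xi$ at a unit vector $v$ is
the sum of $\chi_v$ and the Fubini-Study form of the fiber. This gives the usual formula for Segre forms
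(cf.\ \cite{Gul}),
\begin{equation}\label{segre}
\gamma_j=\binom{n+j}{j}\int\chi_v^{\,j}\,dv,
\end{equation}
where $dv$ is the invariant probability measure on the unit sphere of $\widehat T_x$. In particular $\gamma_j\ge0$.
The form $\gamma_1$ is the curvature of $\det G$.
\end{num}

The numerical input is the following case of the refined B\'ezout theorem \cite[\S12.3]{Ful}.

\begin{lemma}\label{bezout}
For every subvariety $Z\subset X$ of dimension $k$,
\begin{equation*}
\sum_{j=0}^kc_j\cdot H^{k-j}\cdot Z\le d\,H^k\cdot Z.
\end{equation*}
In particular $(d-1)H-c_1$ is nef.
\end{lemma}

\begin{proof}
Let $J\subset\bP^{2r+1}$ be the projectivization of the product of the affine cones over $Z$ and $X$. It has dimension
$n+k+1$ and degree $d\deg Z$. The linear equations of the diagonal define a copy of $Z$ in $J$. On the cones it is the
graph of the inclusion, and the cone over $X$ is smooth outside the vertex. So the blow-up of $J$ along this copy has
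exceptional divisor $E=\rho^{-1}(Z)$. The class $H-E$ is base point free and restricts to $[\Xi]$ on $E$. Therefore
\begin{equation*}
d\deg Z\ge H^{n+k+1}-(H-E)^{n+k+1}=\sum_iH^i\cdot(H-E)^{n+k-i}\cdot E=\sum_jc_j\cdot H^{k-j}\cdot Z.\qedhere
\end{equation*}
\end{proof}

\begin{num}[The criterion of Chen and Fang-Ma]\label{pde}
We use the following case of the numerical criterion in \cite{FM}, which extends the theorem of Chen \cite{Chen} on the
$J$-equation. Let $L$ be an ample class on $X$ with a K\"ahler form $\alpha_0\in L$, and let $1\le j\le n-1$. Let $\Gamma$
be a closed real $(j,j)$-form with $\Gamma\ge\varepsilon\alpha_0^j$ for some $\varepsilon>0$. Suppose that
\begin{equation*}
\binom kj[\Gamma]\cdot L^{k-j}\cdot Z<L^k\cdot Z
\end{equation*}
for all subvarieties $Z$ of dimension $k\ge j$. Then there is a K\"ahler form $\alpha\in L$ with
\begin{equation*}
\alpha^n=\binom nj\Gamma\wedge\alpha^{n-j}+c\,\alpha_0^n,
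\end{equation*}
where the constant $c>0$ is determined by integration.

Taking $\Gamma=\gamma+\varepsilon\alpha_0^j$ with $\varepsilon$ small, we get the following consequence. Let $\gamma\ge0$ be
a closed $(j,j)$-form. If there is a $\theta<1$ with $\binom kj[\gamma]\cdot L^{k-j}\cdot Z\le\theta L^k\cdot Z$ for all
$Z$ as above, then $L$ contains a K\"ahler form $\alpha$ with $\binom nj\gamma\wedge\alpha^{n-j}<\alpha^n$ everywhere.
\end{num}

We now give three criteria for positivity. The first is an estimate of the kind used by Skoda \cite{Sko}. Put
\begin{equation*}
b_n=\frac{2(n-1)^2(n+1)}{n+2}=4\binom{n-1}2+6-\frac{18}{n+2}.
\end{equation*}

\begin{proposition}\label{criteria}
Let $1\le a\le e$ and $t\ge1$. The bundle $(\wedge^aG^\vee)(t)$ admits a Nakano positive metric in each of the following cases.
\begin{enumerate}
\item[\textup{(a)}] $\det G\cong\cO_X(\sigma)$ and $t>(e-a+1)\sigma$.
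\item[\textup{(b)}] For some $\theta<1$ and all subvarieties $Z$ of dimension $k\ge1$, we have
$k\,c_1\cdot H^{k-1}\cdot Z\le\theta\,t\,H^k\cdot Z$.
\item[\textup{(c)}] $L=tH-c_1$ is ample, and for some $\theta<1$ and all surfaces $\Sigma\subset X$ we have
$b_n\,c_2\cdot\Sigma\le\theta L^2\cdot\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
The bundle $\wedge^aG^\vee$ is a subbundle of a flat bundle. Its Nakano form is therefore minus the square norm of its
second fundamental form \cite[VII.6]{Dem}. For $u=\sum_j\xi_j\otimes u_j$ in $T_xX\otimes\wedge^aG_x^\vee$, this reads
\begin{equation}\label{nakano}
\Theta(u)=-\sum_vQ_v(u)=-(n+1)\int Q_v(u)\,dv,\qquad Q_v(u)=\Big|\sum_j\iota(\beta_v\xi_j)u_j\Big|^2.
\end{equation}
Here $\iota$ is contraction, and the first sum runs over an orthonormal basis of $\widehat T_x$. For a Hermitian form
$\chi$ on $T_xX$ we write $\chi(u)=\sum_{j,l}\chi(\xi_j,\xi_l)\langle u_j,u_l\rangle$. Twisting by a line bundle with
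curvature $\chi$ adds $\chi(u)$ to $\Theta(u)$.

Fix a K\"ahler form $\alpha$ and a unit vector $v$. Choose the $\xi_j$ to be an $\alpha$-orthonormal basis which
diagonalizes $\chi_v$, with eigenvalues $\lambda_j\ge0$. If $\lambda_j\ne0$, write
$\beta_v\xi_j=\sqrt{\lambda_j}\,\epsilon_j$. These $\epsilon_j$ are part of an orthonormal basis of $G_x$. We have
$\alpha(u)=\sum|u_j|^2$ and $\chi_v(u)=\sum\lambda_j|u_j|^2$.

(a) For a multi-index $I$ of length $a-1$, the coefficient of $\epsilon_I^\vee$ in
$\sum\sqrt{\lambda_j}\,\iota(\epsilon_j)u_j$ is a sum of at most $e-a+1$ terms. By Cauchy-Schwarz,
$Q_v(u)\le(e-a+1)\chi_v(u)$. By \eqref{segre} and \eqref{nakano}, $\wedge^aG^\vee\otimes(\det G)^{e-a+1}$ is Nakano
semipositive. This proves (a).

For the other two cases we start from
\begin{equation}\label{triangle}
Q_v(u)\le\Big(\sum_j\sqrt{\lambda_j}\,|u_j|\Big)^2.
\end{equation}

(b) By (\ref{pde}) with $j=1$ there is a K\"ahler form $\alpha\in tH$ with $n\gamma_1\wedge\alpha^{n-1}<\alpha^n$.
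From \eqref{triangle} we get $Q_v(u)\le(\sum\lambda_j)\alpha(u)$, and
$\sum\lambda_j=n\chi_v\wedge\alpha^{n-1}/\alpha^n$. Integrating over $v$ gives $-\Theta(u)<\alpha(u)$ for $u\ne0$.

(c) If $\dim Z=k\ge2$, a positive multiple of $L^{k-2}\cdot Z$ is an effective $2$-cycle. So (\ref{pde}) applies with
$j=2$ and $\gamma=b_n\gamma_2/\binom n2$. It gives a K\"ahler form $\alpha\in L$ with
$b_n\gamma_2\wedge\alpha^{n-2}<\alpha^n$.

Expand the square in \eqref{triangle} and apply Cauchy-Schwarz to the mixed terms. We have
\begin{equation*}
\sum_{j\ne l}\lambda_j\lambda_l=n(n-1)\frac{\chi_v^2\wedge\alpha^{n-2}}{\alpha^n},\qquad
\sum_{j\ne l}|u_j|^2|u_l|^2\le\frac{n-1}n\,\alpha(u)^2,
\end{equation*}
and hence
\begin{equation*}
Q_v(u)\le\chi_v(u)+(n-1)\Big(\frac{\chi_v^2\wedge\alpha^{n-2}}{\alpha^n}\Big)^{1/2}\alpha(u).
\end{equation*}
Integrate over $v$, using the concavity of the square root and \eqref{segre}. For $u\ne0$ the result is
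\begin{equation*}
-\Theta(u)\le\gamma_1(u)+\Big(b_n\frac{\gamma_2\wedge\alpha^{n-2}}{\alpha^n}\Big)^{1/2}\alpha(u)<\gamma_1(u)+\alpha(u).
\end{equation*}
As $\gamma_1+\alpha$ is the curvature of a metric on $\cO_X(t)$, this proves (c).
\end{proof}

Criterion (c) will settle the case $d\ge\binom{n-1}2+2$, and (a) the case $e\le n-2$. In the remaining range we verify
(b), by showing that $X$ has Picard number one or is fibered over a curve. We need two lemmas.

\begin{lemma}\label{subcan}
If $c_1\equiv\sigma H$ with an integer $\sigma$, then $(\sigma-1)e\le d-2$.
\end{lemma}

\begin{proof}
Otherwise $\sigma\ge2$ and $e\ge(d-1)/(\sigma-1)$. Then (\ref{facts})(b) gives
\begin{equation*}
g\le\sum_{j=1}^{\sigma-2}(d-1)\Big(1-\frac j{\sigma-1}\Big)=\frac{(d-1)(\sigma-2)}2,
\end{equation*}
whereas $2g-2=(\sigma-2)d$ by adjunction.
\end{proof}

The second lemma is a special case of the optimal bend-and-break theorem of Jovanovic, Lehmann and Riedl \cite{JLR}.
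We include a proof of this case.

\begin{lemma}\label{lines}
Let $X'\subset\bP^r$ be a projective manifold of dimension $m$, and $C\subset X'$ a smooth irreducible curve with
$-K_{X'}\cdot C>\frac{m+1}2\deg C$. Then every point of $C$ lies on a line in $X'$.
\end{lemma}

\begin{proof}
The scheme of lines in $X'$ is proper. By the usual reduction we may therefore work over an algebraically closed field of
characteristic $p$, and assume for a contradiction that only finitely many points of $C$ lie on lines.

Let $f\colon C'\to X'$ be the composite of a high power of Frobenius with the inclusion of $C$. Put $\cL=f^*\cO(1)$,
$D=\deg\cL$ and $b=\lfloor D/2\rfloor+1$. Choose distinct points $z_1,\dots,z_b\in C'$ whose images lie on no line. The
deformations of $f$ which fix all $f(z_i)$ and the isomorphism class of $\cL$ have a component $W$ of dimension at least
\begin{equation*}
-K_{X'}\cdot f_*C'+m(1-g(C))-mb-g(C).
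\end{equation*}
By hypothesis this is $\ge b$ when $D$ is large. Regard $W$ as a subset of the projective space of nonzero
$(r+1)$-tuples $s$ of sections of $\cL$. On the closure $\overline W$, the vector $s(z_i)$ lies on the fixed
one-dimensional subspace $f(z_i)$, so $s(z_i)=0$ is a single linear condition. Hence some $s\in\overline W$ vanishes
at all $z_i$. As $2b>D$, some $z_i$ is a simple base point of $s$.

Choose a smooth pointed curve $(T,0)\to(\overline W,s)$ whose general point maps to $W$, and resolve the rational map
$C'\times T\dashrightarrow X'$. The components of the special fiber over $(z_i,0)$ form a connected curve. Its degree,
counted with multiplicities, is the multiplicity of the base point, which is $1$. So its image is a line. This line
contains $f(z_i)$, because the strict transform of $z_i\times T$ meets the curve and is mapped to $f(z_i)$. This is a
contradiction.
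\end{proof}

\begin{proposition}\label{small}
Suppose that $e\ge n-1$ and $d\le\binom{n-1}2+1$. Then every subvariety $Z\subset X$ of dimension $k\ge1$ satisfies
\begin{equation*}
k\,c_1\cdot H^{k-1}\cdot Z\le(2d-2)\,H^k\cdot Z.
\end{equation*}
\end{proposition}

\begin{proof}
Since $d\ge e+1\ge n$, we have $n\ge4$.

\emph{Step 1: infinitely many lines pass through a general point of $X$.} Put $y=d-\frac{n+1}2$. Then
$0\le y\le\frac{(n-1)(n-3)}2$. By (\ref{facts})(b) and convexity,
\begin{equation*}
2g\le2\int_{1/2}^\infty\max\big(d-1-(n-1)z,0\big)\,dz=\frac{y^2}{n-1}\le\frac{n-3}2\,y
=\frac{n-4}2\,d+\frac{2d-(n-3)(n+1)}4.
\end{equation*}
The last fraction is at most $(7-n)/4$, so $2g-2<\frac{n-4}2d$. Let $x\in X$ be general, $X'$ a general hyperplane
section through $x$, and $C\subset X'$ a general curve section through $x$. Then
\begin{equation*}
-K_{X'}\cdot C=(n-2)d-(2g-2)>\frac n2\,d.
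\end{equation*}
By Lemma \ref{lines}, $X'$ contains a line through $x$. A general hyperplane through $x$ contains none of finitely many
given lines, so $X$ contains infinitely many lines through $x$. We choose an irreducible component $\mathcal V$ of the
scheme of lines in $X$ with infinitely many members through a general point.

\emph{Step 2: an inequality for fibers.} Let $\Phi\subset X$ be a connected submanifold of codimension $m<n$ with trivial
normal bundle, and put $G_\Phi=N_{\Phi/\bP^r}(-1)$. The sequence
$0\to\cO_\Phi(-1)^{m}\to G_\Phi\to G|_\Phi\to0$ shows that the left side in Lemma \ref{bezout}, for $Z=\Phi$, equals
$\int_\Phi c(G_\Phi)(1-H)^{-m-1}$. All terms in its expansion are nonnegative, as $G_\Phi$ is globally generated.
Keeping the first two, we find
\begin{equation}\label{fib}
\binom nm\deg\Phi+\binom{n-1}m\,c_1(G_\Phi)\cdot H^{n-m-1}\le d\deg\Phi.
\end{equation}

\emph{Step 3: the contraction.} Call two points equivalent if they are joined by a chain of lines from $\mathcal V$. On a
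dense open subset of $X$ there is a proper morphism whose fibers are equivalence classes (Campana; see
\cite[IV.4.16]{Kol}). A general fiber $\Phi$ is as in Step 2, and its codimension is $m\le n-2$ by Step 1. By \eqref{fib},
$\binom nm\le d<\binom n2$. Hence $m\le1$.

Bonavero, Casagrande and Druel \cite[Theorem 2]{BCD} show that a covering quasi-unsplit family of rational curves, such as
$\mathcal V$, spans an extremal ray of the Mori cone if its general equivalence class has codimension at most $3$. This
ray is $K_X$-negative, since a general member $\ell$ of $\mathcal V$ is free. Its contraction $\phi\colon X\to B$
contracts the general equivalence classes, so $B$ is a point or a smooth curve. Put $\sigma=c_1\cdot\ell$, a
nonnegative integer. Then $D=c_1-\sigma H$ is a pullback from $B$.

If $B$ is a point, we have to show that $n\sigma\le2d-2$. For $\sigma\le1$ this follows from $d\ge n$. For $\sigma\ge2$,
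Lemma \ref{subcan} gives
\begin{equation*}
2d-2-n\sigma\ge2(\sigma-1)(n-1)+2-n\sigma=(\sigma-2)(n-2)\ge0.
\end{equation*}

If $B$ is a curve, apply \eqref{fib} to a general fiber $\Phi$ of $\phi$. Here $m=1$ and
$c_1(G_\Phi)\equiv(\sigma-1)H$, so $(n-1)\sigma\le d-1$. Put $s=d-1-\sigma>0$. The class $sH-D=(d-1)H-c_1$ is nef by
Lemma \ref{bezout}, and $D^2\equiv0$. Therefore
\begin{equation*}
0\le(sH-D)^k\cdot Z=s^{k-1}\big(sH^k-kD\cdot H^{k-1}\big)\cdot Z.
\end{equation*}
It follows that $k\,c_1\cdot H^{k-1}\cdot Z\le(k\sigma+s)H^k\cdot Z$, and $k\sigma+s\le(n-1)\sigma+d-1\le2d-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Note that $(\wedge^aN^\vee)(k+n+1)=(\wedge^aG^\vee)(k+n+1-a)$.

Suppose first that $e\le n-2$. By the Barth-Larsen theorem \cite[\S3.2]{Laz2}, $\det G\cong\cO_X(\sigma)$ for an integer
$\sigma$. Lemma \ref{subcan} gives
\begin{equation*}
(e-a+1)\sigma\le d-2+(e-a+1)<d+n+1-a.
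\end{equation*}
By Proposition \ref{criteria}(a), $X$ has property $(P_d)$, hence also $(P_{2d-2})$.

Now let $e\ge n-1$ and $t=2d-1$. Since only $a\le n$ occurs in $(P_{2d-2})$, it suffices to show that all
$(\wedge^aG^\vee)(t)$ are Nakano positive. If $d\le\binom{n-1}2+1$, this follows from Propositions \ref{small} and
\ref{criteria}(b).

Finally let $d\ge\binom{n-1}2+2$, so that $b_n<4d$. The class $L=tH-c_1$ is ample by Lemma \ref{bezout}. For a surface
$\Sigma\subset X$ put $h_0=H^2\cdot\Sigma$, $h_1=c_1\cdot H\cdot\Sigma$ and $h_2=c_2\cdot\Sigma$. These numbers and
$c_1^2\cdot\Sigma$ are nonnegative, and $h_1+h_2\le(d-1)h_0$ by Lemma \ref{bezout}. In particular $th_0\ge2h_2$. Hence
\begin{equation*}
L^2\cdot\Sigma\ge t(th_0-2h_1)\ge t(h_0+2h_2)\ge(2t+2)h_2=4d\;c_2\cdot\Sigma.
\end{equation*}
So Proposition \ref{criteria}(c) applies with $\theta=b_n/(4d)$.
\end{proof}

\section{Open problems}

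\begin{num}[The factor $3$]
Does every projective manifold have property $(P_d)$? We have shown this for $e\le n-2$. By Theorem \ref{newton}, a
positive answer would give $\reg(X)\le2d-1$ in general.
\end{num}

\begin{num}[The last divisions]
The bound of Theorem \ref{newton} is the sum of the number of divisions and the degree needed for one division. The
conjecture leaves no room for such a sum. Our proof divides on the whole fiber at every step, although the $i$-th
division matters only at the points $p_i,\dots,p_d$. Can one use this to carry out the last divisions in lower degrees?
The difficulty is that these subschemes of the fibers need not be local complete intersections.
\end{num}

\begin{num}[Inner projections]
Projection from $e$ general points of $X$ has degree $d-e$. A version of Theorem \ref{newton} for this projection might
bring the constant $12$ close to $3$, and make the separate treatment of scrolls unnecessary. One would have to control
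the poles of the $w_b$ along the exceptional divisors.
\end{num}

\end{document}
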